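\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{step}{Step}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Zbar}{\overline{\ZZ}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Char}{\mathcal{X}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Low genus curves in unbounded dimension]{Low Genus Curves on Compact Shimura Varieties of Unbounded Dimension}
\author{Claude}
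\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Notation and Convention}

A curve is a smooth connected projective curve over $\CC$, unless it is called stable. A curve \emph{in} a variety is the normalization of an irreducible closed subvariety of dimension one. The field $\Qbar\subset\CC$ has ring of integers $\Zbar$, and $\rho^\sigma$ is the conjugate of a representation $\rho$ by $\sigma\in\Gal(\Qbar/\QQ)$.

Let $\rho,\rho'$ be representations of the fundamental groups of curves $C,C'$. The pairs $(C,\rho)$ and $(C',\rho')$ are \emph{equivalent} if an orientation-preserving homeomorphism $C\to C'$ pulls $\rho'$ back to a representation isomorphic to $\rho$. The word \emph{definable} refers to the o-minimal structure $\RR_{\mathrm{an}}$ of globally subanalytic sets.

\section{Introduction}

Since Mazur's theorem on the torsion of elliptic curves, many invariants of an abelian variety have been conjectured to be bounded in terms of its dimension and its field of definition. Coleman's conjecture predicts this for the endomorphism ring. Over the function field of a complex curve, it becomes a question about moduli spaces: which Shimura varieties contain a curve of given genus that lies in no smaller Shimura variety?

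Li \cite{Li} answers this for two series of compact Shimura surfaces over fields of fixed degree. When the discriminant is large, the compact Picard modular surfaces have no curve of genus $g$, and on the compact Hilbert modular surfaces considered there every such curve is special. Related results bound level structures \cite{Nadel,HT,Brunebarbe} and torsion points \cite{BT,LY}. All of these fix the dimension. So does the basic finiteness theorem of the subject \cite{Deligne}:

\begin{theorem*}[Deligne]
On a fixed smooth complex variety, only finitely many $\QQ$-local systems of a fixed rank underlie a polarized variation of $\ZZ$-Hodge structure.
\end{theorem*}

Two extensions of this theorem are closest to our work. Engel and Tayou \cite{ET} let the variety move in a smooth projective family, for anisotropic monodromy and fixed rank over $\ZZ$. Litt \cite{Litt} fixes the curve and proves an $\ell$-adic finiteness theorem which, in the presence of a level structure, allows the field of coefficients to vary.

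In this paper the curve and the field vary together. We show that for compact Shimura varieties of a given Dynkin type with a level structure, no bound on the dimension needs to be assumed: it follows from the bound on the genus. Our setting is the following.

\begin{equation}\label{setting}\tag{\textbf{CptShimura}}
\parbox{\dimexpr\linewidth-10em}{\strut
Let $F$ be a totally real number field of any degree, $H$ an absolutely simple adjoint group over $F$, and $G=\Res_{F/\QQ}H$, with Lie algebra $\mathfrak g$. Suppose that the symmetric space $\mathcal D$ of $G(\RR)$ is Hermitian of positive dimension. Let $\Gamma\subset G(\QQ)\cap G(\RR)^0$ be a congruence subgroup such that $X=\Gamma\backslash\mathcal D$ is compact.\strut}
\end{equation}

We say that $X$ has \emph{level $N$} if $\Gamma$ acts trivially on $\Lambda/N\Lambda$ for some $\Gamma$-stable lattice $\Lambda\subset\mathfrak g$. A curve in $X$ is \emph{generic} if it lies in no proper special subvariety.

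\begin{theorem}\label{thm:shimura}
Fix $g$, $r$ and $N\ge3$. Among the varieties $X$ in \eqref{setting} with $\dim H\le r$ and level $N$, only finitely many contain a generic curve of genus $g$. In particular, the existence of such a curve bounds $\dim X$ and the degree and discriminant of $F$.
\end{theorem}

A bound on $\dim H$ restricts only the Dynkin type. The case $r=3$ covers compact quotients of polydiscs of every dimension, and $r=8$ covers compact quotients of arbitrary powers of the $2$-ball.

Some hypothesis on $\Gamma$ or $F$ is necessary. The modular embeddings \cite{CW} of the triangle groups $(2,3,p)$, for primes $p\ge 7$, give generic rational curves in compact quaternionic Shimura varieties over all the fields $\QQ(\cos(2\pi/p))$. The level can, however, be exchanged for a condition on $F$ at a single prime.

\begin{theorem}\label{thm:nolevel}
Fix $g,r,s,f$ and a prime $\ell$. Consider the varieties $X$ in \eqref{setting} with $\dim H\le r$ and $[F_\lambda:\QQ_\ell]\le f$ for all $\lambda\mid\ell$. Only finitely many of them contain a generic curve of genus $g$ with at most $s$ points over the elliptic locus.
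\end{theorem}

Here the elliptic locus is the image of the points of $\mathcal D$ with nontrivial stabilizer. The theorem applies, for example, to all real multiquadratic fields at once. For abelian varieties we obtain a form of Coleman's conjecture that does not mention the dimension.

\begin{theorem}\label{thm:abelian}
Fix $g$ and $N\ge3$. Consider non-isotrivial abelian varieties $A$ over function fields $K$ of curves of genus $g$ such that $A[N]\subset A(K)$, and $\End(A)\otimes\QQ$ is a totally indefinite quaternion division algebra over a totally real field of degree $\frac12\dim A$. Only finitely many rings occur as $\End(A)$. In particular, $\dim A$ is bounded.
\end{theorem}

These three results follow from a theorem on local systems. Fix $N\ge3$, a prime $\ell\mid N$ and an embedding $\Qbar\to\Qbar_\ell$. We call an irreducible representation $\rho:\pi_1(C)\to\GL_r(\Qbar)$ \emph{admissible} if:
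\begin{enumerate}[label=(A\arabic*)]
\item in some basis, its matrices have entries in $\Zbar$ and are congruent to $1$ modulo $N$;
\item every $\rho^\sigma$ underlies a polarized complex variation of Hodge structure on $C$;
\item the associated $\ell$-adic representation is arithmetic (Section~\ref{sub:arithmetic});
\item its image contains no unipotent element other than $1$.
\end{enumerate}
Conditions (A2) and (A3) hold for every local system of geometric origin.

\begin{theorem}\label{thm:main}
Fix $g\ge2$, $r$ and $N\ge 3$. Up to equivalence, there are only finitely many pairs $(C,\rho)$ with $C$ of genus $g$ and $\rho$ admissible of rank $r$.
\end{theorem}

The arguments of Deligne and Li use the finiteness of the set of algebraic integers with bounded degree and bounded conjugates. Without a bound on the degree this set is infinite, and we argue differently. Given infinitely many admissible representations, we take their Zariski closure $Y$ in the character variety. An auxiliary polynomial argument, in the tradition of Fekete \cite{Fekete} and Bombieri--Pila \cite{BP}, shows that whole real components of $Y$ consist of variations of Hodge structure. The congruences modulo $N$ then show that only finitely many trace \emph{functions} on $Y$ satisfy a given bound on these components. This replaces the missing finiteness. It allows us to deform infinitely many of our representations, along algebraic families, to a single curve, where Litt's theorem applies.

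The proof is not effective. It does not treat noncompact Shimura varieties, and it does not replace genus by gonality. It also does not contain the theorems of \cite{Li}, which allow an unbounded number of elliptic points.

\section{Background}

From here to the end of Section~\ref{sub:proofmain}, the integers $g\ge2$, $r$ and $N\ge3$ are fixed.

\subsection{Character varieties and variations of Hodge structure}

For a finitely generated group $\Pi$, let $\Char(\Pi)$ be its reduced $\GL_r$-character variety over $\QQ$. A complex point $y$ is the class of a semisimple representation $\rho_y$. The coordinate ring is generated by finitely many of the functions $t_\alpha(y)=\operatorname{tr}\rho_y(\alpha)$, $\alpha\in\Pi$. Irreducibility is a Zariski open condition defined over $\QQ$. A surjection of groups induces a closed embedding of character varieties.

An irreducible complex representation $\rho$ of $\pi_1(C)$ is \emph{Hodge on $C$} if it underlies a polarized complex variation of Hodge structure. This means that its flat bundle carries a flat Hermitian form $Q$ and a filtration $\mathcal F^\bullet$ by holomorphic subbundles with the following properties: $\nabla\mathcal F^p\subset\mathcal F^{p-1}\otimes\Omega^1_C$, the form $Q$ is nondegenerate on each $\mathcal F^p$, and $(-1)^pQ$ is positive on $\mathcal F^p\cap(\mathcal F^{p+1})^\perp$. These positive forms define the Hodge norm. We use the following standard facts.

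\begin{enumerate}[label=(H\arabic*)]
\item The filtration is unique up to a shift of indices, and its Hodge numbers have no gaps \cite{Deligne}. Hence the period map takes values in one of finitely many period domains $D$.
\item Give each $D$ an invariant Hermitian metric, scaled so that the Hodge norms at two points at distance $t$ differ by a factor of at most $e^t$. There is $c_0=c_0(r)$ such that horizontal holomorphic maps from hyperbolic Riemann surfaces to $D$ are $c_0$-Lipschitz \cite{GS}.
\item We have $\deg\mathcal F^p\ge0$, by the semistability of the associated Higgs bundle \cite{Simpson92}.
\item For fixed $C$, the Hodge representations form a closed real analytic subset of the irreducible locus of $\Char(\pi_1(C))(\CC)$. Indeed, they correspond to the stable Higgs bundles fixed by $\CC^*$ \cite{Simpson92}, and the correspondence is real analytic on the stable locus \cite{Fujiki,Simpson97}.
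\end{enumerate}
Since a Hodge representation preserves $Q$, it is fixed by the antiholomorphic involution $\kappa:\rho\mapsto\bar\rho^{\vee}$ of the character variety.

\subsection{Arithmetic representations}\label{sub:arithmetic}

Choose a model of $C$ over a finitely generated field $k\subset\CC$. A continuous irreducible $\ell$-adic representation of the profinite completion of $\pi_1(C)$ is \emph{arithmetic} if its isomorphism class has finite orbit under $\Gal(\bar k/k)$. This does not depend on the model. It is equivalent to the definition in \cite{Litt}, by Proposition 3.1.1 there. We need the following case of \cite[Theorem 1.1.3]{Litt}.

\begin{theorem}[Litt]\label{thm:litt}
On a fixed curve, there are only finitely many isomorphism classes of irreducible arithmetic $\Qbar_\ell$-representations of rank $r$ which in some basis are integral and congruent to $1$ modulo $\ell$.
\end{theorem}

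\begin{lemma}\label{lem:transport}
Let $\mathcal C\to S$ be an algebraic family of curves over an irreducible normal complex variety, and let $s,s'\in S(\CC)$. Suppose that $\rho$ is arithmetic on $C_s$ and that its class is fixed by $\pi_1(S(\CC),s)$. Then the transport of $\rho$ to $C_{s'}$ along any path is arithmetic.
\end{lemma}
\begin{proof}
Descend the family and the two points to a finitely generated field $k$. The \'etale fundamental group of $S_k$ acts by outer automorphisms on the profinite completion of $\pi_1(C_s)$, and the stabilizer of the character of $\rho$ is closed. The stabilizer contains the geometric fundamental group of $S$ and an open subgroup of the Galois section at $s$. It therefore has finite index, and so meets the Galois section at $s'$ in a subgroup of finite index.
\end{proof}

\subsection{Families of stable curves}\label{sub:charts}

Fix $\varepsilon>0$ with $e^{c_0\varepsilon}\le 3/2$. A \emph{chart} is a Kuranishi family $\mathcal C\to B$ of a stable curve of genus $g$, where $B$ is a polydisc. We write $\Pi=\pi_1(\mathcal C)$, and $B^\circ$ for the connected open set over which the fibres $C_b$ are smooth. We take $B$ so small that the family extends to a larger polydisc, over which the following hold.

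\begin{enumerate}[label=(C\arabic*)]
\item Near each node of the central fibre, the family is given by $uv=a(b)$ with $|u|,|v|<1$ and $|a(b)|<1/4$. The complement of the \emph{necks} $\{|u|,|v|<1/2\}$ is a differentiably trivial family. We fix a section of it as base point.
\item For $b\in B^\circ$, the map $\pi_1(C_b)\to\Pi$ is onto. Its kernel is normally generated by the \emph{vanishing cycles}, that is, the core curves of the necks. Near $b$, the family is a Kuranishi family of $C_b$.
\item For $b\in B^\circ$, each vanishing cycle is freely homotopic to a loop of hyperbolic length less than $\varepsilon$.
\end{enumerate}
The last condition holds once the $a(b)$ are small, since the necks then have large modulus. By compactness, finitely many charts cover $\overline M_g$. We fix such charts $B_i$, with groups $\Pi_i$.

\subsection{Definable sets}

We use three results on definable sets.
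\begin{enumerate}[label=(D\arabic*)]
\item A definable set is a finite union of real analytic submanifolds, and it has the same dimension as its closure \cite{DM}.
\item Suppose that a sequence of compact sets of dimension less than $m$, taken from one bounded definable family, converges in the Hausdorff metric. Then the limit is definable and has dimension less than $m$ \cite{LS,Dries}.
\item A definable closed complex analytic subset of a quasi-projective variety is algebraic \cite{PS}.
\end{enumerate}

\section{Geometry of Hodge representations}

\subsection{Short geodesics and necks}

The level structure kills the monodromy around short geodesics, whatever the field of coefficients.

\begin{lemma}\label{lem:short}
Let $\gamma$ be a vanishing cycle on a smooth fibre $C_b$ of a chart. If $\rho$ is Hodge on $C_b$, then the eigenvalues of $\rho(\gamma)$ have modulus at most $3/2$. If $\rho$ is admissible, then $\rho(\gamma)=1$.
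\end{lemma}
\begin{proof}
The first statement follows from (H2) and (C3). Let $\rho$ be admissible and let $\lambda$ be an eigenvalue of $\rho(\gamma)$. Then $(\lambda-1)/N$ is an algebraic integer whose conjugates all have modulus at most $5/6$. Thus $\lambda=1$, and (A4) gives $\rho(\gamma)=1$.
\end{proof}

A neck can be arbitrarily long, but its image under a single-valued period map cannot. Bounding the monodromy across collars is also the central step of \cite{ET}. When the monodromy around the neck is trivial, no integrality is needed.

\begin{lemma}\label{lem:neck}
There is $c_1=c_1(r)$ with the following property. If $0<a<1/4$ and $f:\{a<|u|<1\}\to D$ is horizontal and holomorphic, then the image of $\{2a\le|u|\le1/2\}$ has diameter at most $c_1$.
\end{lemma}
\begin{proof}
Use the flat metric of the coordinate $w=\log u$, and let $\delta(w)$ be the distance to the boundary of the cylinder. Applying (H2) to a disc in the universal cover gives $|df|\le2c_0/\delta$.

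Since $D$ is homogeneous, there is $r_0>0$ such that every ball of radius $r_0$ has holomorphic coordinates in which lengths are within a factor $2$ of Euclidean lengths. Suppose that $|df|\le\eta<r_0/7$ on the cylinder $|\operatorname{Re}(w-w_0)|\le3$. This cylinder is mapped into such a ball, and in coordinates
\[
f'(w)=\sum_{n\ne0}a_ne^{n(w-w_0)},\qquad |a_n|\le2\eta e^{-3|n|}.
\]
There is no constant term because $f$ is single-valued. Hence
\[
|df(w_0)|\le 8\eta/(e^3-1)<\eta/2.
\]
Fix $\delta_0>14c_0/r_0$. By induction on $j$, we have $|df|\le2^{1-j}c_0/\delta_0$ wherever $\delta\ge\delta_0+3j$. On the rest of the region $\delta\ge\log2$ we have $|df|\le2c_0/\log2$. Integrating these bounds proves the lemma.
\end{proof}

\begin{proposition}\label{prop:bounded}
Fix a chart and $\alpha\in\Pi$. There is a constant $c(\alpha)$ such that, whenever a representation $\rho$ of $\Pi$ is Hodge on some $C_b$ with $b\in B^\circ$, the operator $\rho(\alpha)$ has norm at most $c(\alpha)$ for the Hodge norm at the base point.
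\end{proposition}
\begin{proof}
Represent $\alpha$ by a loop in the central fibre made of finitely many arcs outside the necks and finitely many passages through necks. Carry the arcs to $C_b$ by the trivialization in (C1), and join them by any paths through the corresponding necks. The result still represents $\alpha$.

The arcs are covered by a bounded number of coordinate discs of fixed size, so their hyperbolic lengths are bounded independently of $b$. By (H2), the period map moves a bounded distance along them. On the annulus around each neck the period map is single-valued, because $\rho$ factors through $\Pi$. By Lemma~\ref{lem:neck}, it moves a bounded distance across each passage as well.
\end{proof}

\subsection{The locus of Hodge representations}

\begin{proposition}\label{prop:definable}
For each chart, the set
\[
\mathcal V=\{(b,y)\in B^\circ\times\Char(\Pi)(\CC):\rho_y\text{ is irreducible and Hodge on }C_b\}
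\]
is bounded and definable.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:bounded}, there is a compact semialgebraic subset $R'$ of $R=\operatorname{Hom}(\Pi,\GL_r(\CC))$ which contains a conjugate of every representation that occurs. So $\mathcal V$ is bounded.

The flat bundles $\mathcal E_\rho$ form a holomorphic vector bundle on $\mathcal C\times R$. It has a relative connection with values in the relative dualizing sheaf $\omega$, which is relatively ample. For large $n$, the groups $H^1(C_b,\mathcal E_\rho\otimes\omega^n)$ vanish for all $(b,\rho)$ in a neighbourhood of $\overline B\times R'$. The spaces $W_{b,\rho}=H^0(C_b,\mathcal E_\rho\otimes\omega^n)$ then form a holomorphic vector bundle there.

On a smooth fibre, consecutive Harder--Narasimhan slopes of $\mathcal E_\rho$ differ by at most $2g-2$. Otherwise a subbundle of positive degree would be preserved by the connection. Thus all subsheaves have degree at most $r(r-1)(2g-2)$. By (H3), all quotients of a Hodge subbundle $\mathcal F^p$ have degree at least $-r(r-1)(2g-2)$. So we may take $n$ so large that every $\mathcal F^p\otimes\omega^n$ is globally generated.

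It follows that an irreducible $\rho\in R'$ is Hodge on $C_b$ exactly when there are a $\rho$-invariant Hermitian form $Q$ and subspaces $W^p\subset W_{b,\rho}$, $0\le p\le r$, such that at every point of $C_b$:
\begin{enumerate}[label=(\roman*)]
\item the values of the $W^p$ form a filtration $\mathcal F^p\otimes\omega^n$ of the fibre, whose dimensions do not depend on the point;
\item the covariant derivatives of the elements of $W^p$, in a local trivialization of $\omega$, lie in $\mathcal F^{p-1}$;
\item $Q$ polarizes $\mathcal F^\bullet$.
\end{enumerate}
This is a first-order condition in finitely many analytic functions restricted to compact sets. The pairs $(b,\rho)$ satisfying it form a definable set, whose image is $\mathcal V$.
\end{proof}

Let $\pi$ be a surface group of genus $g$. A point of the Teichm\"uller space $\mathcal T_g$ is a pair $(C,\phi)$, where the marking $\phi:\pi_1(C)\to\pi$ is an orientation-preserving isomorphism up to conjugation. The next statement is due to Simpson \cite[Section 12]{Simpson97}; see \cite{HZ} for recent work on these loci in rank two. We recall the argument, since our representations need not be integral.

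\begin{proposition}\label{prop:analytic}
For an irreducible complex representation $\rho$ of $\pi$, the set of $(C,\phi)$ such that $\rho\circ\phi$ is Hodge on $C$ is a closed complex analytic subset of $\mathcal T_g$.
\end{proposition}
\begin{proof}
There are finitely many possible Hodge numbers, and finitely many invariant forms $Q$ up to positive scalars. Fix both. Inside the relative Douady space of filtrations of the flat bundle over $\mathcal T_g$, transversality is a closed analytic condition and being polarized by $Q$ is an open condition. So the period maps form an analytic space $\mathcal H$ over $\mathcal T_g$.

Over a compact subset of $\mathcal T_g$, the period maps are uniformly Lipschitz by (H2). Hence generators of $\pi$ move the image of the base point a bounded distance. Since $\rho$ is irreducible, it fixes no point at infinity of the symmetric space of $\mathrm U(Q)$, so these images stay in a compact subset of $D$. By Montel's theorem, $\mathcal H\to\mathcal T_g$ is proper. Its image is closed and analytic by Remmert's theorem.
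\end{proof}

\section{Bounds from Galois orbits}

This section uses no Hodge theory. We work in the following setting.

\begin{equation}\label{limit}\tag{\textbf{Limit}}
\parbox{\dimexpr\linewidth-7em}{\strut
Let $Y\subset\Char(\pi)$ be a closed subvariety, irreducible over $\QQ$, of dimension $m\ge1$. Let $x_k\in Y(\Qbar)$ be classes of irreducible representations $\rho_k$ satisfying (A1) and (A4). Suppose that each proper closed $\QQ$-subvariety of $Y$ contains only finitely many $x_k$, and that all conjugates of the $x_k$ lie in a compact set $\Omega\subset Y(\CC)$. Suppose that the uniform probability measures $\mu_k$ on the Galois orbits converge weakly to $\mu$.\strut}
\end{equation}

Call $f\in\QQ[Y]$ \emph{integral} if $f(x_k)\in\Zbar$ for all $k$. Every $t_\alpha$ is integral, so every element of $\QQ[Y]$ has a nonzero integer multiple which is integral.

\begin{lemma}\label{lem:product}
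If $f\in\QQ[Y]$ is integral and nonzero, then $\int\log|f|\,d\mu\ge0$.
\end{lemma}
\begin{proof}
For large $k$, the number $f(x_k)$ is a nonzero algebraic integer, so $\int\log|f|\,d\mu_k\ge0$. The function $\log|f|$ is upper semicontinuous on $\Omega$, so the inequality passes to the limit.
\end{proof}

\subsection{The support of the limit measure}

\begin{proposition}\label{prop:nomass}
The measure $\mu$ vanishes on every proper closed $\QQ$-subvariety of $Y$, and on every definable subset of $Y(\CC)$ of real dimension less than $m$.
\end{proposition}
\begin{proof}
The first statement follows from Lemma~\ref{lem:product}. For the second, choose traces $t_1,\dots,t_m$ which are algebraically independent in $\QQ[Y]$. By (D1) and countable additivity, it suffices to treat a set $K=\varphi([-1,1]^e)$, where $e<m$, the map $\varphi$ is real analytic, and each $t_i\circ\varphi$ extends holomorphically to a neighbourhood of the closed polydisc of radius $4$ in $\CC^e$.

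Consider the polynomials $P(t_1,\dots,t_m)$ of degree less than $n$ in each variable with coefficients in $\{0,\dots,2^n-1\}$. There are $2^{n^{m+1}}$ of them. For some $c>0$ independent of $n$, we have $|P|\le2^{cn}$ on $\Omega$ and $|P\circ\varphi|\le2^{cn}$ on the polydisc. The Taylor coefficients of $P\circ\varphi$ therefore satisfy $|a_\nu|\le2^{cn}4^{-|\nu|}$.

Fix a positive integer $A$. Then
\[
\sum_{|\nu|\ge An}|a_\nu|\le2^e\,2^{(c-A)n}.
\]
There are at most $(An)^e$ other coefficients. Rounding each of them to precision $2^{-An}(An)^{-e}$ gives $2^{O_A(n^{e+1})}$ possible outcomes. Since $e<m$, two of our polynomials give the same outcome when $n$ is large. Their difference $f$ is integral and nonzero, and satisfies
\[
|f|\le2^{cn+1}\ \text{ on }\Omega,\qquad |f|\le2^{(c-A)n+O(1)}\ \text{ on }K.
\]
Lemma~\ref{lem:product} gives $0\le cn-A\mu(K)n+O(1)$. Thus $\mu(K)\le c/A$ for every $A$.
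\end{proof}

\subsection{Bounded trace functions}

The next proposition is the main use of the level structure. It takes the place of the finiteness of integers of bounded size in Deligne's argument.

\begin{proposition}\label{prop:northcott}
For each $c>0$, only finitely many elements of $\QQ[Y]$ are of the form $t_\alpha|_Y$ with $\alpha\in\pi$ and $|t_\alpha|\le c$ almost everywhere for $\mu$.
\end{proposition}
\begin{proof}
Put $\pi_{(1)}=\pi$, and let $\pi_{(j+1)}$ be generated by the commutators and $N$-th powers in $\pi_{(j)}$. These are normal subgroups of finite index. In $\GL_r(\Zbar)$, the quotient of the congruence subgroup of level $N^j$ by that of level $N^{j+1}$ is abelian and killed by $N$. Hence every $\rho_k$ is trivial modulo $N^j$ on $\pi_{(j)}$.

Choose $j$ with $N^j>2c$. Suppose that $\alpha$ and $\beta$ satisfy the bound and lie in the same coset of $\pi_{(j)}$. Then $f=(t_\alpha-t_\beta)/N^j$ is integral, and $|f|\le2c/N^j<1$ almost everywhere. By Lemma~\ref{lem:product}, $f=0$ on $Y$. So there are at most $[\pi:\pi_{(j)}]$ such functions.
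\end{proof}

We also need a version of Lemma~\ref{lem:short} for the whole of $Y$.

\begin{lemma}\label{lem:shortY}
Let $\gamma\in\pi$. Suppose that for $\mu$-almost every $y$, the eigenvalues of $\rho_y(\gamma)$ have modulus at most $3/2$. Then $\rho_k(\gamma)=1$ for every $k$.
\end{lemma}
\begin{proof}
Write the characteristic polynomial of $(\rho_y(\gamma)-1)/N$ as $z^r+f_1(y)z^{r-1}+\dots+f_r(y)$. The functions $f_j\in\QQ[Y]$ are integral. Suppose that they are not all zero, and let $f_j$ be the last nonzero one. At each point of $Y$ at most $j$ roots are nonzero, so $\pm f_j(y)$ is a product of $j$ roots. Thus $|f_j|\le(5/6)^j$ almost everywhere, contrary to Lemma~\ref{lem:product}. Hence every $\rho_k(\gamma)$ is unipotent, and (A4) applies.
\end{proof}

\section{Proof of main theorems}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sub:proofmain}

Suppose that $(C_k,\rho_k)$ is an infinite sequence of inequivalent admissible pairs. We will move infinitely many of the $\rho_k$ to one curve and contradict Theorem~\ref{thm:litt}. We pass to subsequences without changing notation.

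\begin{step}
\textit{The limit measure.}

We may assume that $C_k=C_{b_k}$ with all $b_k$ in one chart $B_1$. By Lemma~\ref{lem:short}, each $\rho_k$ factors through $\Pi_1$. Let $\pi$ be the fundamental group of a fixed smooth fibre of this chart. Paths in $B_1^\circ$ give markings $\phi_k:\pi_1(C_k)\to\pi$ compatible with the maps to $\Pi_1$. From now on we regard $\rho_k$ as a representation of $\pi$, with class
\[
x_k\in\Char(\Pi_1)(\Qbar)\subset\Char(\pi)(\Qbar).
\]
These points are distinct, because the pairs are inequivalent.

Let $Y$ be minimal among the closed $\QQ$-subvarieties of $\Char(\Pi_1)$ which contain infinitely many $x_k$, and discard the other points. Then $Y$ is irreducible over $\QQ$, of dimension $m\ge1$. By (A2) and Proposition~\ref{prop:bounded}, all conjugates of the $x_k$ lie in a compact set. After taking a weakly convergent subsequence, we are in the setting \eqref{limit}.
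\end{step}

\begin{step}
\textit{A set of full measure is Hodge on $C_k$ for all large $k$.}

The conjugates of the $x_k$ are Zariski dense in $Y(\CC)$ and are fixed by $\kappa$. So $\kappa$ preserves $Y(\CC)$, and $\mu$ is supported on its fixed locus. Let $Y^\circ$ be the set of smooth points of $Y$ which are irreducible representations. The fixed locus of $\kappa$ in $Y^\circ(\CC)$ is a semialgebraic real analytic manifold of dimension $m$, so it has finitely many components. Let $M$ be the union of those of positive measure. By Proposition~\ref{prop:nomass}, $\mu(M)=1$.

We claim that for large $k$, every point of $M$ is Hodge on $C_k$. Let $M'$ be a component of $M$, and let $Z_b$ be the set of points of $M'$ which are Hodge on $C_b$. By Proposition~\ref{prop:definable}, the $Z_b$ form a bounded definable family. If $Z_{b_k}\ne M'$, then by (H4) it is a proper real analytic subset of the connected manifold $M'$, and so has dimension less than $m$.

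Suppose that this happens for infinitely many $k$. Any $y\in M'\cap\operatorname{supp}\mu$ is a limit of points $y_k$, with $y_k$ conjugate to $x_k$. For large $k$ the point $y_k$ lies in $M'$, since it is close to $y$ and fixed by $\kappa$. Hence $y_k\in Z_{b_k}$. Along a subsequence, the closures of the $Z_{b_k}$ therefore converge to a set containing $M'\cap\operatorname{supp}\mu$. By (D2), the limit is definable of dimension less than $m$. Proposition~\ref{prop:nomass} then gives $\mu(M')=0$, a contradiction.

Now define
\[
T=\{(C,\phi)\in\mathcal T_g:\rho_y\circ\phi\text{ is Hodge on }C\text{ for every }y\in M\}.
\]
By Proposition~\ref{prop:analytic}, $T$ is an intersection of closed complex analytic sets, so it is closed and analytic. We have shown that $(C_k,\phi_k)\in T$ for all large $k$.
\end{step}

\begin{step}
\textit{Finiteness of the markings restricted to $Y$.}

For $(C,\phi)\in T$, we call the morphism $\phi^*|_Y:Y\to\Char(\pi_1(C))$ a \emph{Hodge embedding} for $C$. We claim that for each chart $B_i$ there is a finite set $\Psi_i$ of morphisms $Y\to\Char(\Pi_i)$ such that every Hodge embedding for every smooth fibre of that chart comes from $\Psi_i$.

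Let $(C_b,\phi)\in T$ with $b\in B_i^\circ$, and let $\gamma$ be a vanishing cycle. By Lemma~\ref{lem:short}, the eigenvalues of $\rho_y(\phi(\gamma))$ have modulus at most $3/2$ for all $y\in M$. By Lemma~\ref{lem:shortY}, every $\rho_k\circ\phi$ factors through $\Pi_i$. The $x_k$ are dense in $Y$, so $\phi^*|_Y$ is a morphism $\psi:Y\to\Char(\Pi_i)$.

Choose a finite set $E_i\subset\Pi_i$ whose traces generate the coordinate ring of $\Char(\Pi_i)$. For $\alpha\in E_i$, the function $t_\alpha\circ\psi$ equals $t_\beta|_Y$ for some $\beta\in\pi$. By Proposition~\ref{prop:bounded}, it is bounded on $M$ by $r\,c(\alpha)$, independently of $b$ and $\phi$. Proposition~\ref{prop:northcott} leaves finitely many possibilities for each of these functions, and they determine $\psi$. This proves the claim.

We take $\Psi_i$ to consist only of morphisms which do occur. Note that, in particular, each curve has only finitely many Hodge embeddings.
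\end{step}

\begin{step}
\textit{The image of $T$ in the moduli space is algebraic.}

For $\psi\in\Psi_i$, put
\[
B_i(\psi)=\{b\in B_i^\circ:\psi(y)\text{ is Hodge on }C_b\text{ for every }y\in M\}.
\]
This set is definable by Proposition~\ref{prop:definable}. Since $B_i^\circ$ is connected, at every $b\in B_i^\circ$ the morphism $\psi$ is induced by some marking $\phi$. By (C2), this marking identifies a neighbourhood of $b$ with a neighbourhood of $(C_b,\phi)$ in $\mathcal T_g$, and it identifies $B_i(\psi)$ with $T$ there. So $B_i(\psi)$ is closed and analytic in $B_i^\circ$.

Let $S_e\subset M_g$ be the image of the union of the $e$-dimensional irreducible components of $T$. By Step 3, its preimage in $B_i^\circ$ is the union of the $e$-dimensional components of the finitely many sets $B_i(\psi)$. This union is definable: for each $\psi$, take the closure in $B_i^\circ$ of the set of points where $B_i(\psi)$ has local real dimension $2e$. Thus $S_e$ is closed, analytic and definable, and is empty or of pure dimension $e$. By (D3), it is algebraic.
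\end{step}

\begin{step}
\textit{Moving the representations to one curve.}

Let $M_g[3]$ be the fine moduli space of curves with level $3$ structure, and let $p:\mathcal T_g\to M_g[3]$ be the covering map. Choose an irreducible component $T_k$ of $T$ through $(C_k,\phi_k)$. If $\dim T_k=e$, then $p(T_k)$ lies in an irreducible component $S$ of the preimage of $S_e$ in $M_g[3]$. There are finitely many such varieties, so we may assume that $S$ does not depend on $k$.

For dimension reasons, $T_k$ is an irreducible component of $p^{-1}(S)$. Its normalization is therefore a connected Galois covering of the normalization $S^\nu$ of $S$. The covering group $G_k$ is the stabilizer of $T_k$ in the deck group of $p$. In particular, $p(T_k)=S$.

Fix a point of $S$, with underlying curve $C_*$, and choose markings $\phi'_k$ with $(C_*,\phi'_k)\in T_k$. By Step 3, we may assume that the Hodge embedding $(\phi'_k)^*|_Y$ does not depend on $k$. It is injective, so the representations $\rho_k\circ\phi'_k$ of $\pi_1(C_*)$ are pairwise non-isomorphic.

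For $\gamma\in G_k$, the point $(C_*,\gamma\circ\phi'_k)$ lies in $T$, so $(\phi'_k)^*\circ\gamma^*|_Y$ is a Hodge embedding for $C_*$. There are finitely many of these. Hence a subgroup of finite index in $G_k$ fixes $Y$ pointwise. It defines a finite \'etale cover $S'\to S^\nu$, which is algebraic by the Riemann existence theorem. The monodromy of the family of curves over $S'$ fixes the class of $\rho_k$.

Apply Lemma~\ref{lem:transport} to this family, using a path in the normalization of $T_k$ from a point over $(C_k,\phi_k)$ to a point over $(C_*,\phi'_k)$. By (A3), it shows that $\rho_k\circ\phi'_k$ is arithmetic on $C_*$. We have found infinitely many irreducible arithmetic representations on $C_*$, all congruent to $1$ modulo $\ell$. This contradicts Theorem~\ref{thm:litt}. \qed
\end{step}

\subsection{Proof of Theorem~\ref{thm:shimura}}

We prove that only finitely many pairs $(G,\Gamma)$ occur up to isomorphism. This suffices, because $\mathcal D$ has only finitely many invariant complex structures.

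Since $N\ge3$, the group $\Gamma$ is torsion-free. A generic curve $C$ in $X$ therefore has genus at least $2$ and gives a homomorphism $\pi_1(C)\to\Gamma$. Let $\Delta$ be its image. It is infinite because $C\to X$ is not constant. By \cite{Andre}, the identity component of its Zariski closure is normal in the generic Mumford--Tate group, which is $G$. As $G$ is simple over $\QQ$, the group $\Delta$ is Zariski dense in $G$.

It follows that $\mathfrak g\otimes\Qbar$ is the direct sum of the distinct Galois conjugates of an irreducible representation $\rho$ of rank $\dim H$. We check that $\rho$ is admissible. For (A1), intersect this summand with $\Lambda\otimes\Zbar$. The intersection is a free direct summand, since $\Zbar$ is a B\'ezout domain. Condition (A2) holds because $\mathfrak g$ underlies a polarized variation of Hodge structure on $X$. The local system $\mathfrak g\otimes\QQ_\ell$ descends to a number field by the theory of canonical models \cite{Milne}, and $C\to X$ is defined over a finitely generated field. This gives (A3). Finally, (A4) follows from the compactness of $X$ \cite{BHC}.

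By Theorem~\ref{thm:main}, there are finitely many $\rho$ up to equivalence. Each determines the rational representation $\mathfrak g$, hence the group $\Delta$ and its Zariski closure $G$.

It remains to fix $\Delta\subset G(\QQ)$ and bound the number of $\Gamma$. Let $\widetilde G$ be the simply connected cover of $G$. The preimage of $\Delta$ in $\widetilde G(\QQ)$ is Zariski dense, and its closure $K_\Delta$ in $\widetilde G(\mathbb A_f)$ is compact and open by strong approximation \cite{Nori}. Every congruence subgroup containing $\Delta$ contains the image of $\widetilde G(\QQ)\cap K_\Delta$. This image is a fixed lattice in the group of automorphisms of $\mathcal D$, so it lies in only finitely many lattices \cite{Wang}. \qed

\subsection{Proof of Theorem~\ref{thm:nolevel}}

Choose a $\Gamma$-stable $\mathcal O_F$-lattice $\Lambda\subset\mathfrak g$, and let $\Gamma'$ be the kernel of the action of $\Gamma$ on $\Lambda/\ell^2\Lambda$. The variety $X'=\Gamma'\backslash\mathcal D$ has level $\ell^2\ge4$. For each $\lambda\mid\ell$, the module $\Lambda_\lambda/\ell^2\Lambda_\lambda$ has at most $\ell^{2rf}$ elements. So $\Gamma/\Gamma'$ embeds in a product of groups whose orders are bounded by a constant $c=c(\ell,r,f)$.

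Let $U\subset C$ be the complement of the points over the elliptic locus. The group $\pi_1(U)$ has at most $2g+s$ generators. The intersection of the kernels of all its homomorphisms to groups of order at most $c$ therefore has bounded index, and it maps into $\Gamma'$. The corresponding cover of $C$ has bounded genus and maps onto a generic curve in $X'$. By the proof of Theorem~\ref{thm:shimura}, only finitely many pairs $(G,\Gamma')$ occur. By \cite{Wang}, the same is true of $(G,\Gamma)$. \qed

\subsection{Proof of Theorem~\ref{thm:abelian}}

Let $K=\CC(C)$ and $\mathcal B=\End(A)\otimes\QQ$. Let $V$ be the rational first homology of a smooth fibre. It has rank one over $\mathcal B$, so the monodromy lies in the division algebra $\mathcal B^{\mathrm{op}}$ and has no unipotent element other than $1$. The local monodromies are quasi-unipotent and congruent to $1$ modulo $N$. They are therefore unipotent, hence trivial. Thus $A$ has good reduction everywhere, and $g\ge2$ because $A$ is not isotrivial.

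Since $\mathcal B$ is totally indefinite, $V\otimes\RR=\bigoplus_\sigma V_\sigma^{\oplus2}$, where $\sigma$ runs over the embeddings of its centre. Each $V_\sigma$ is a variation of rank two and type $\{(-1,0),(0,-1)\}$. One of them has nonconstant period map, so it is absolutely irreducible. The others are its Galois conjugates, so they are absolutely irreducible too. They are of geometric origin, and they satisfy (A1) because $A[N]\subset A(K)$. Hence they are admissible.

By (H1), any flat isomorphism between two of the $V_\sigma$ respects the Hodge filtration. So $\End(A)$ is the full ring of endomorphisms of the integral homology which commute with the monodromy. The representation $V$ is semisimple and its commutant $\mathcal B$ is a division algebra, so $V$ is irreducible over $\QQ$. It is therefore determined by any one $V_\sigma$.

By Theorem~\ref{thm:main}, there are finitely many $V$ up to equivalence. By the Jordan--Zassenhaus theorem, each contains finitely many stable lattices up to isomorphism. The rings $\End(A)$ are among the endomorphism rings of these lattices. \qed

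\end{document}
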